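\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsfonts,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dist}{\mathop{\mathrm{dist}}}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[theorem]{\bf Remark}

\begin{document}

\title{\bf Localization on quantum graphs with\\ Kirchhoff conditions and random edge lengths}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the Kirchhoff Laplacian on the metric graph spanned by $\ZZ^d$, $d\ge2$, with independent identically distributed edge lengths. Its spectrum is the whole half-line, so there is no gap whose edge could carry localized states. We show that intervals of Anderson localization nevertheless occur in every dimension. If the lengths take finitely many values that are not all odd multiples of one number, then the localized wave numbers have positive density. Bernoulli laws are included, and on bounded energy ranges the result persists for nearby laws with a density. For two incommensurate lengths, dynamical localization alternately holds and fails infinitely often as the energy grows.
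\end{abstract}

\section{Introduction}

In dimension greater than one, most proofs of Anderson localization start from strong disorder or from an edge of the spectrum. For classical waves the edge is usually that of a gap of a periodic background medium \cite{FK}. A network of wires with random lengths and Kirchhoff junctions offers neither starting point. It has no potential and no coupling constant, and its spectrum is $[0,\infty)$ for every distribution of the lengths. At the bottom of the spectrum it behaves like an acoustic medium, for which homogenization forces eigenfunctions to spread \cite{DG}. It is thus unclear whether geometric disorder of this kind can localize anything, especially in dimension three or more.

On radial trees the question is one-dimensional, and localization is known \cite{HP}, also for Bernoulli laws \cite{DFS}. On trees with independent, weakly random lengths there is absolutely continuous spectrum \cite{ASW}. For graphs over $\ZZ^d$, localization near spectral edges was proved for random edge potentials in \cite{EHS} and for random vertex couplings in \cite{KP0}. Klopp and Pankrashkin \cite{KP} treated random lengths with a Lipschitz density and a vertex coupling $\alpha\ne0$, again near spectral edges, and singled out the Kirchhoff case $\alpha=0$ as open. Lenz, Peyerimhoff, Post and Veseli\'c \cite{LPPV} proved a Wegner estimate for smooth laws. Among the open problems on random quantum graphs they listed localization for Bernoulli disorder, where the lack of unique continuation is an obstacle.

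We prove localization for $\alpha=0$ in every dimension $d\ge2$, for a class of laws that contains almost all Bernoulli laws as well as some laws satisfying the hypotheses of \cite{KP}. It takes place in the interior of the spectrum, and for finitely supported laws at arbitrarily high energies. We know of no earlier proof of localization for this operator in dimension three or more.

The mechanism is frustration. If $kl$ is close to a multiple of $\pi$, an edge of length $l$ nearly forces a wave with wave number $k$ to take equal or opposite values at its two ends. Around a square with an odd number of edges of the second kind, these constraints are incompatible. The wave then cannot propagate in a typical region, and the spectrum near $k^2$ comes only from rare unfrustrated regions. Lifshitz tails caused by random fluxes go back to Nakamura \cite{Na}, see also \cite{KNNN}. Here the fluxes are produced by the lengths. To find suitable $k$ we use the linear flow on a torus of phases, as in \cite{BG}.

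We use multiscale analysis \cite{FS,vDK}, and the main work is a Wegner estimate that needs no regularity of the law. For Bernoulli potentials near a spectral edge, such estimates were derived from unique continuation by Bourgain and Kenig \cite{BK} in the continuum. On the lattice this was done by Ding and Smart \cite{DS}, Li and Zhang \cite{LZ} and, in all dimensions, Li, Liu and Zhang \cite{LLZ}. Those results concern monotone diagonal disorder, whereas a change of length is off-diagonal and in general not monotone. We use only the elementary cone property of lattice equations, and we remove resonant directions one at a time. Both ideas appear in Imbrie's work \cite{Im}, and the cone property is combined with a martingale argument in \cite{LSZ}. We add a count of the solutions that decay across a slab, and a simultaneous change of all lengths at a vertex, which is monotone up to a gauge transformation.

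Two recent preprints on the Anderson model with uniform site potentials announce pure point spectrum at every disorder for $d=2$ \cite{OA2} and absolutely continuous spectrum at weak disorder for $d\ge3$ \cite{OA1}. We do not use them. The second suggests that for $d\ge3$ localization should not be expected at all energies in our model.

\section{Random length model with Kirchhoff conditions}

Let $d\ge2$ and let $h_1,\dots,h_d$ be the canonical basis of $\ZZ^d$. The edges $e=(x,x+h_j)$ carry independent lengths $l_e$ with a common law $\mu$, supported in $[l_{\min},l_{\max}]\subset(0,\infty)$. The operator $H$ acts as $f\mapsto-f''$ in $\bigoplus_eL^2[0,l_e]$. Its domain consists of the functions in $\bigoplus_eH^2[0,l_e]$ that are continuous at the vertices and whose outgoing derivatives sum to zero at each vertex. This is the operator $H^\omega(0)$ of \cite{KP}.

If all lengths equal $l$, then for each $k\ge0$ the plane wave
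\begin{equation}\label{plane}
f_e(s)=\exp\big(ik\,(l(x_1+\dots+x_d)+s)\big),\qquad e=(x,x+h_j),
\end{equation}
solves $-f''=k^2f$ and satisfies the vertex conditions. Almost surely there are arbitrarily large cubes in which all lengths are arbitrarily close to a given point of the support of $\mu$. The usual Weyl sequences therefore show that the spectrum of $H$ is $[0,\infty)$ almost surely.

Let $1_e$ denote restriction to the edge $e$. For an interval $J$ put
\[
Q_J(e,e')=\sup\big\{\|1_e\,g(H)\,1_{e'}\|:\ g\in C(\RR),\ |g|\le1,\ g=0\text{ outside }J\big\}.
\]
We say that $H$ is \emph{localized on $J$} if the following two statements hold.
\begin{itemize}
\item Almost surely the spectrum in $J$ is pure point and the eigenfunctions decay exponentially.
\item There are $C,\beta>0$ such that $\EE\,Q_J(e,e')\le C\exp(-\dist(e,e')^\beta)$ for all $e,e'$, the distance being taken in $\ZZ^d$.
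\end{itemize}
The second statement is strong dynamical localization, since $g$ may contain the factor $e^{-i\tau E}$ for any time $\tau$.

For $k,l>0$ write
\[
kl=\pi j+\theta_k(l),\qquad j\in\ZZ,\quad \theta_k(l)\in[-\pi/2,\pi/2),\qquad \sigma_k(l)=(-1)^j .
\]
Let $0<\kappa,t<1$. We call $k$ \emph{$(\kappa,t)$-frustrated} if, for one choice of the sign, the set $R=\{l:\ \kappa t\le\pm\theta_k(l)\le t\}$ has the following properties.
\begin{itemize}
\item[(F1)] $\mu\{l\notin R:\ |\sin kl|\le\delta\}\le e^{-1/t}\delta$ for all $\delta\in(0,1]$.
\item[(F2)] $\mu\{\sigma_k=1\}\ge\kappa$ and $\mu\{\sigma_k=-1\}\ge\kappa$.
\item[(F3)] There are Borel sets $A_1,A_2\subset R$ with $\mu(A_i)\ge\kappa$, on each of which $\sigma_k$ is constant, such that $|\theta_k(l')|-|\theta_k(l)|\ge\kappa t$ for $l\in A_1$, $l'\in A_2$.
\end{itemize}
Condition (F1) holds in particular if $\mu(R)=1$. No regularity of $\mu$ is required on $R$. Our main result is

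\begin{theorem}\label{th1}
For every $d\ge2$ and $\kappa\in(0,1)$ there is $t_0>0$ with the following property. If $t\le t_0$ and $I$ is a compact interval of $(\kappa,t)$-frustrated wave numbers, then $H$ is localized on $\{k^2:k\in I\}$.
\end{theorem}

It has the following consequence.

\begin{theorem}\label{th2}
Let $d\ge2$. Let $\mu$ be supported on finitely many lengths that are not all odd multiples of one number.

\noindent\textup{(a)} There is an open set $\cK\subset(0,\infty)$ with $\liminf_{N\to\infty}|\cK\cap[0,N]|/N>0$ such that $H$ is localized on $\{k^2:k\in I\}$ for every compact interval $I\subset\cK$.

\noindent\textup{(b)} Given such an $I$ and $C>1$, there is $\eta_0>0$ such that the same conclusion holds for every law $(1-\eta)\mu'+\eta\mu''$ with $0\le\eta\le\eta_0$. Here $\mu'$ is obtained from $\mu$ by moving mass a distance at most $\eta_0$, and $\mu''$ is a law on $[1/C,C]$ with density at most $C$.
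\end{theorem}

The laws in (b) include Lipschitz densities whose support is an interval, as assumed in \cite{KP}. For two incommensurate lengths we can also exhibit energies where dynamical localization fails.

\begin{theorem}\label{th3}
Let $\mu$ be supported on two lengths $l<l'$ with $l'/l$ irrational. Let the interior of $J$ contain $\big(2\pi p/(l'-l)\big)^2$ for some integer $p\ge1$. Then $\sum_{e'}Q_J(e,e')=\infty$ for every edge $e$ and every configuration.
\end{theorem}

For such laws, localized intervals and energies of dynamical delocalization therefore alternate infinitely often. Theorem~\ref{th3} rests on the transparency known from the random dimer model \cite{DWP}.

\begin{rem}
The disorder in Theorem~\ref{th2} may be arbitrarily weak: the two lengths of a Bernoulli law may be arbitrarily close, and either of them arbitrarily rare. For the lengths $1$ and $2$, Theorem~\ref{th1} gives localization on all compact subintervals of a punctured neighborhood of $(p\pi)^2$, for every odd $p$. The assumption $d\ge2$ is necessary, since for $d=1$ the operator is the free Laplacian.

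The results do not cover every law. They say nothing about the uniform law on an interval, or about lengths such as $1$ and $3$, for which no frustration occurs. We also do not determine the spectral type near the energy $0$, and we do not prove that there is absolutely continuous spectrum.
\end{rem}

\section{Finite-volume operators and the multiscale scheme}\label{sec3}

For $\theta\notin\pi\ZZ$ consider the quadratic form
\[
q_\theta(u,v)=\cot\theta\,(u^2+v^2)-\frac{2uv}{\sin\theta}
=\frac12\cot\frac\theta2\,(u-v)^2-\frac12\tan\frac\theta2\,(u+v)^2 .
\]
It satisfies
\begin{equation}\label{q}
q_{\theta+\pi}(u,v)=q_\theta(u,-v),\qquad q_{-\theta}=-q_\theta,\qquad
\partial_\theta q_\theta(u,v)\le-\tfrac12(u^2+v^2).
\end{equation}
Let $M=M(k)$ be the real symmetric nearest-neighbor matrix on $\ZZ^d$ with the form
\[
\langle\psi,M\psi\rangle=t\sum_{e=(x,y)}q_{kl_e}\big(\psi(x),\psi(y)\big).
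\]
Let $f$ be continuous and solve $-f''=k^2f$ on the edges, and let $\psi$ be its restriction to $\ZZ^d$. If $\sin kl_e\ne0$ for the edges at $x$, the Kirchhoff condition at $x$ reads $(M\psi)(x)=0$. Up to a scalar factor this is the reduction used in \cite{KP}. The entries of $M$ between neighbors have modulus at least $t$, and
\begin{equation}\label{row}
\sum_y|M(x,y)|\le4dt\,\max_{e\ni x}|\sin kl_e|^{-1}.
\end{equation}

Until the end of Section~\ref{sec5} we fix a $(\kappa,t)$-frustrated $k$. \emph{All inequalities between explicit quantities are asserted for $t$ sufficiently small in terms of $d$ and $\kappa$.} By (F1) we may assume that $\sin kl_e\ne0$ for all $e$. If the sign in the definition of $R$ is negative, we replace $M$ by $-M$. An edge with $l_e\in R$ then contributes $t\,q_{|\theta_e|}(\psi(x),\sigma_e\psi(y))$ to the form, where $\theta_e=\theta_k(l_e)$ and $\sigma_e=\sigma_k(l_e)$.

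Distances in $\ZZ^d$ are taken in the maximum norm. A box is a product of integer intervals, and an $L$-cube is a box with $L$ points on each side. For a finite set $X$, let $M_X$ be the restriction of $M$ to $X\times X$, let $G_X=M_X^{-1}$, and let $\|\psi\|_X$ be the $\ell^2(X)$ norm. We set $\|G_X\|=\infty$ if $M_X$ is singular. An edge \emph{touches} $X$ if it has an endpoint in $X$. Put
\[
a=\frac1{10d+30},\quad \zeta=\frac a{60},\quad m=t^3,\quad L_0=t^{-30},\quad L_1=L_0^{1/a},\quad m_L=m+L^{-1/4}.
\]
For $L\ge L_0$ one has $m\ge L^{-1/10}$ and $m_L\le2m$.

We now define good cubes. A plaquette, that is, an elementary square, is \emph{frustrated} if the product of its four signs $\sigma_e$ is $-1$. Let $b$ be the largest even integer not exceeding $t^{-1/2}$. The vertices of a $b$-cube split into $b^d/4$ disjoint plaquettes parallel to $h_1,h_2$, which we call standard. An $L$-cube is \emph{tame} if $|\sin kl_e|\ge\exp(-L^{a/4})$ for all edges touching it.
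\begin{itemize}
\item Let $L_0\le L\le L_1$. An $L$-cube is \emph{good} if all edges touching it have lengths in $R$, and every $b$-cube in it has at least $\kappa b^d/8$ frustrated standard plaquettes. Such good cubes are called \emph{basic}.
\item Let $L>L_1$ and put $n=\lceil L^a\rceil\ge L_0$. An $L$-cube $\Lambda$ is \emph{sparse} if it does not contain $n$ bad $n$-cubes at mutual distances at least $2$. It is \emph{good} if it is tame and sparse and $\|G_\Lambda\|\le e^{\sqrt L}$.
\end{itemize}
Here \emph{bad} means not good. Goodness depends only on the edges touching the cube. In a sparse cube, the bad $n$-cubes are covered by fewer than $n$ cubes of side $3n$, as one sees by taking a maximal separated family.

The two probabilistic inputs are the following.

\begin{theorem}[The Wegner estimate]\label{thW}
For every $L$-cube $\Lambda$ with $L>L_1$,
\[
\PP\big\{\Lambda\text{ is tame and sparse, and }\|G_\Lambda\|>e^{\sqrt L}\big\}\le2Le^{-n}.
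\]
\end{theorem}

\begin{theorem}[The initial scale estimate]\label{thI}
Let $\Lambda$ be an $L$-cube with $L_0\le L\le L_1$. It is bad with probability at most $\exp(-L^\zeta)$. If it is good, then it is tame, $|G_\Lambda(x,y)|\le e^{-2m|x-y|}$ for $|x-y|\ge L/10$, and
\begin{equation}\label{gap}
t^2\le M_\Lambda\le t^{-1}.
\end{equation}
The bounds \eqref{gap} remain true if the lengths of the edges at one vertex are replaced by arbitrary elements of $R$.
\end{theorem}

Together they give, for every $L\ge L_0$ and every $L$-cube $\Lambda$,
\begin{equation}\label{bad}
\PP\{\Lambda\text{ is bad}\}\le\exp(-L^\zeta).
\end{equation}
Indeed, let $L>L_1$ and assume \eqref{bad} at the scale $n$. Cubes at distance at least $2$ are independent, so
\begin{equation}\label{sparse}
\PP\{\Lambda\text{ is not sparse}\}\le\big(L^de^{-n^\zeta}\big)^n\le e^{-3n}.
\end{equation}
By (F1), $\Lambda$ fails to be tame with probability at most $2dL^d\exp(-L^{a/4})$. Adding the bound of Theorem~\ref{thW} gives \eqref{bad}.

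The rest of this section is deterministic. Call an $L$-cube $\Lambda$ \emph{regular} if $|\sin kl_e|\ge\frac12\exp(-L^{a/4})$ for the edges touching it, and
\[
\|G_\Lambda\|\le2e^{\sqrt L},\qquad |G_\Lambda(x,y)|\le2e^{-m_L|x-y|}\quad\text{for }|x-y|\ge L/10 .
\]

\begin{lemma}\label{box}
Let $n\ge L_0$ and $m'=m_n-n^{-1/2}$. Let $X$ be a box whose sides are at least $n$, and let $Z$ be the union of the irregular $n$-cubes in $X$. If $\psi\in\RR^X$ vanishes on $Z$, then
\[
|\psi(x)|\le e^n\sum_{y\in X}e^{-m'|x-y|}\,|(M_X\psi)(y)| .
\]
If $Z=\emptyset$, then $M_X$ is invertible and $|G_X(x,y)|\le\min\{e^{n-m'|x-y|},\,4e^{\sqrt n}\}$.
\end{lemma}

\begin{proof}
For $x\in X$ choose an $n$-cube $Q=Q(x)\subset X$ with $x\in Q$ and $\dist(x,X\setminus Q)\ge n/2$. If $x\notin Z$, this cube is regular, and
\[
\psi(x)=\sum_{y\in Q}G_Q(x,y)(M_X\psi)(y)-\sum_{y\in Q,\ z\in X\setminus Q}G_Q(x,y)M(y,z)\psi(z).
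\]
Write this as $\psi=G^0M_X\psi+P\psi$, with the rows $x\in Z$ set equal to zero. In the second sum $|x-y|\ge n/2-1$. Hence, by \eqref{row},
\[
\sum_z|P(x,z)|\,e^{m'|x-z|}\le Cn^d\exp\big(n^{a/4}-\sqrt n/2\big)\le\tfrac12
\]
with $C=C(d)$. Moreover $|G^0(x,y)|\le2e^{\sqrt n}$, and $G^0(x,y)=0$ for $|x-y|\ge n$. Summing $\sum_jP^jG^0$ with and without the exponential weight gives the assertions.
\end{proof}

Let $\Lambda=\{1,\dots,L\}^d$ with $L>L_1$, and let $n=\lceil L^a\rceil$. We introduce layers and slabs,
\[
F_r=\{x\in\Lambda:\ x_1=r\},\qquad \Lambda(r,r')=\{x\in\Lambda:\ r<x_1<r'\},
\]
and put $K=e^{2n}$. Suppose that $r'-r>n$ and that all $n$-cubes in $\Lambda(r,r')$ are regular. Lemma~\ref{box} then gives, for every $\psi\in\RR^\Lambda$ and $r<\rho<r'$,
\begin{equation}\label{slab}
\|\psi\|_{F_\rho}\le K\Big(e^{-m'(\rho-r)}\|\psi\|_{F_r}+e^{-m'(r'-\rho)}\|\psi\|_{F_{r'}}+\|M_\Lambda\psi\|_{\Lambda(r,r')}\Big).
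\end{equation}
The factor $K$ absorbs the bound \eqref{row} and all powers of $L$. Note that $m'\ge m$.

\begin{lemma}\label{decay}
Let $L>L_1$. Suppose that $\|G_\Lambda\|\le e^{2\sqrt L}$ and that $\Lambda$ does not contain $n$ irregular $n$-cubes at mutual distances at least $2$. Then $|G_\Lambda(x,y)|\le e^{-m_L|x-y|}$ for $|x-y|\ge L/10$.
\end{lemma}

\begin{proof}
We may assume $|x-y|=x_1-y_1$. Let $\psi=G_\Lambda(\cdot,y)$ and $w(r)=\|\psi\|_{\{z_1\ge r\}}$. The function $w$ is nonincreasing and at most $e^{2\sqrt L}$. Put $\delta=\lceil L^{2/3}\rceil$.

Let $y_1\le r$ and $r'-r\ge2\delta$, and suppose that all $n$-cubes in $\Lambda(r,r')$ are regular. Let $\chi$ be the indicator of $\{z_1\ge r'-\delta\}$. The vector $M_\Lambda(\chi\psi)$ is supported on the layers $r'-\delta-1$ and $r'-\delta$. Estimating $\psi$ there by \eqref{slab}, we get
\[
w(r')\le\|G_\Lambda\|\,\|M_\Lambda(\chi\psi)\|\le e^{3\sqrt L}\big(e^{-m'(r'-r-\delta)}w(r)+e^{-m'\delta}w(r')\big).
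\]
Since $m'\delta\ge3\sqrt L+1$, it follows that $w(r')\le e^{-m'(r'-r-2\delta)}w(r)$. This inequality is trivial if $r'-r<2\delta$.

Remove from $[y_1,x_1]$ the projections of the fewer than $n$ cubes of side $3n$ that cover the irregular cubes. Applying the inequality on each of the at most $n$ remaining intervals, we obtain
\[
|G_\Lambda(x,y)|\le\exp\big(2\sqrt L-m'(|x-y|-3n\delta)\big)\le e^{-(m'-L^{-1/4})|x-y|}.
\]
Finally, $m'-L^{-1/4}\ge m_L$.
\end{proof}

By Theorem~\ref{thI}, Lemma~\ref{decay} and induction on the scale, \emph{every good cube is regular}, even without the factors $2$ and $\frac12$ in the definition.

\section{Proof of theorem \ref{thW} (Wegner estimate)}

We keep the notation $\Lambda,n,F_r,K$, write $M$ for $M_\Lambda$, and put
\[
s=n^2,\qquad T=n^3,\qquad W=e^{\sqrt L/2},\qquad\varepsilon=e^{-mT/2}.
\]
A slab is \emph{clean} if all its $n$-cubes are good. We shall reveal the lengths from left to right and count the approximate solutions that are still decaying. In a clean slab this number cannot increase, and we show that it has a fair chance to decrease.

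\paragraph{Paths.}
An \emph{advancing path} is a sequence of vertices whose steps belong to $\{h_1,\ 2h_1,\ h_1\pm h_j\ (j\ge2)\}$. Suppose that $x,x+h_1\in\Lambda$, that $x+h_1$ lies in a clean slab or $\Lambda$ is tame, and that $|(M\psi)(x+h_1)|\le t|\psi(x)|/2$. Since $|M(x+h_1,x)|\ge t$, the equation at $x+h_1$ and \eqref{row} yield an advancing step from $x$ to some $y\in\Lambda$ with
\begin{equation}\label{cone}
|\psi(y)|\ge\exp(-2n^{1/4})\,|\psi(x)| .
\end{equation}
This is the cone property. The next lemma finds on every such path a point near which the Green function is essentially that of a positive operator. Let $S(x)$ consist of $x$ and its $2d$ neighbors.

\begin{lemma}\label{quiet}
Let $p\ge L_0$, and let $X$ be a box with sides at least $p$, all of whose $p$-cubes are good. Every advancing path in $X$ with $\lfloor p/20\rfloor$ steps contains a point $x$ with the following property. There is a basic cube $Q_0\subset X$ containing $S(x)\cap X$ such that
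\[
|G_X(z,z')-G_{Q_0}(z,z')|\le e^{-\sqrt{L_0}}\qquad\text{for }z,z'\in S(x)\cap X .
\]
\end{lemma}

\begin{proof}
Let $Q$ be the $p$-cube attached to the first point of the path in the proof of Lemma~\ref{box}. For every $x$ on the path, $S(x)\cap X$ has distance at least $p/3$ from $X\setminus Q$. We use the resolvent identity, the decay of $G_Q$ and the bound $|G_X|\le4e^{\sqrt p}$. They show that $G_X$ and $G_Q$ differ on $S(x)\cap X$ by at most $\frac14e^{-\sqrt p}$. If $p\le L_1$, we take $Q_0=Q$.

Otherwise $Q$ is sparse. Put $p'=\lceil p^a\rceil$. The first coordinate of the path runs through an interval of length at least $\lfloor p/20\rfloor$. This interval contains one of length at least $p^{3/4}$ that misses the projections of all bad $p'$-cubes of $Q$. Let $X'$ be the corresponding slab of $Q$, and consider the part of the path in the middle third of $X'$. For $x$ in this part we have $S(x)\cap X'=S(x)\cap X$. On this set, by the resolvent identity, Lemma~\ref{box} for $X'$ and $\|G_Q\|\le e^{\sqrt p}$, the kernels $G_Q$ and $G_{X'}$ differ by at most
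\[
\exp\big(2\sqrt p-mp^{3/4}/4\big)\le\tfrac14e^{-\sqrt p}.
\]
This part of the path has more than $p'$ steps, so we can repeat the argument with $X'$ and $p'$. The errors from all scales sum to at most $e^{-\sqrt{L_0}}$.
\end{proof}

\paragraph{Counting decaying solutions.}
For $\psi\in\RR^\Lambda$ put
\[
c_r(\psi)=\|\psi\|^2_{F_r}+W^2\|M\psi\|^2_{\{x_1<r\}}+W^{-1}\|\psi\|^2_{\{x_1\le r\}} .
\]
Let $\nu(r)$ be the largest dimension of a subspace whose nonzero elements satisfy $c_{r+s}(\psi)<\|\psi\|_{F_r}^2$. It is measurable with respect to the $\sigma$-algebra $\cF_r$ generated by the lengths of the edges touching $\Lambda\cap\{x_1<r+s\}$.

If $\Lambda$ is tame and sparse, then
\begin{equation}\label{count}
\nu(r)\le n(3n)^d\le n^{d+2}.
\end{equation}
To see this, let $\psi$ vanish on all bad $n$-cubes. Lemma~\ref{box} for the box $\Lambda\cap\{x_1<r+s\}$ gives
\[
\|\psi\|_{F_r}\le K\big(e^{-ms}\|\psi\|_{F_{r+s}}+\|M\psi\|_{\{x_1<r+s\}}\big)\le c_{r+s}(\psi)^{1/2}.
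\]
So the subspace in the definition of $\nu(r)$ contains no such $\psi\ne0$.

Now let $r'=r+T$, let $\Lambda(r,r'+s)$ be clean, and suppose $c_{r'+s}(\psi)<\|\psi\|_{F_{r'}}^2$. We claim that
\begin{equation}\label{mono}
\|\psi\|_{F_{r'}}\le2Ke^{-mT}\|\psi\|_{F_r},\qquad c_{r+s}(\psi)\le e^{-ms}\|\psi\|_{F_r}^2 .
\end{equation}
The first bound follows from \eqref{slab} on $\Lambda(r,r'+s)$ with $\rho=r'$, since $K(e^{-ms}+W^{-1})\le1/2$. Taking $\rho=r+s$ then gives $\|\psi\|_{F_{r+s}}\le2Ke^{-ms}\|\psi\|_{F_r}$. The other two terms of $c_{r+s}(\psi)$ sum to at most $c_{r'+s}(\psi)<\|\psi\|_{F_{r'}}^2$, and the second bound follows. In particular,
\begin{equation}\label{mono2}
\nu(r+T)\le\nu(r)\qquad\text{if }\Lambda(r,r+T+s)\text{ is clean}.
\end{equation}

We say that a configuration \emph{stalls at $r$} if $\Lambda(r,r+T+s)$ is clean and $\nu(r+T)=\nu(r)\ge1$. This event belongs to $\cF_{r+T}$.

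\begin{lemma}\label{switch}
If $r\ge1$ and $r+T+s\le L$, then $\PP\{\text{no stall at }r\mid\cF_r\}\ge n^{-2d-1}$.
\end{lemma}

\begin{proof}
Fix the lengths that generate $\cF_r$. We may assume $\nu(r)\ge1$. Put $r'=r+T$ and $X=\Lambda(r,r')$.

\emph{Step 1: a distinguished solution.} On $\RR^{F_r}$ consider the nonnegative quadratic form
\[
\mathfrak c(u)=\min\{c_{r+s}(\psi):\ \psi|_{F_r}=u\}.
\]
Its spectral projection $\Pi$ for the interval $[0,1)$ has rank $\nu(r)$. Choose $x^0\in F_r$ with $\Pi(x^0,x^0)\ge L^{-d}$, and put $u_0=\Pi\delta_{x^0}/\|\Pi\delta_{x^0}\|$. These objects depend only on the fixed lengths.

Let $\omega$ be a configuration that stalls at $r$, and let $V$ be a subspace realizing $\nu(r')$. For $\psi\in V$ and $u=\psi|_{F_r}$, the bounds \eqref{mono} give
\[
\|(1-\Pi)u\|^2\le\mathfrak c(u)\le e^{-ms}\|u\|^2,
\]
and $u\ne0$ unless $\psi=0$. Hence $\psi\mapsto\Pi u$ is injective on $V$. Since $\nu(r')=\nu(r)$, it maps $V$ onto the range of $\Pi$. Let $\psi\in V$ be the preimage of $u_0$. Then $\|u\|\le2$, and
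\begin{equation}\label{dist}
\Pi(\psi|_{F_r})=u_0,\qquad c_{r'+s}(\psi)\le\|\psi\|_{F_{r'}}^2\le\varepsilon^2,\qquad |\psi(x^0)|\ge\tfrac12L^{-d/2}.
\end{equation}

By \eqref{cone} there is an advancing path of $2s$ steps from $x^0$ along which
\[
|\psi|\ge\tfrac12L^{-d/2}\exp(-4n^{9/4})\ge\varepsilon^{1/10}.
\]
Apply Lemma~\ref{quiet} in $X$ to the part of this path that begins at step $s+2$. We obtain a basic cube $Q_0$ and a point $x$ in the set
\[
Y=\{y\in\Lambda:\ |y-x^0|\le4s,\ y_1\ge r+s+2\}.
\]
With $S=S(x)\cap\Lambda$ we have $\|\psi\|_S\ge\varepsilon^{1/10}$. The edges at points of $Y$ are not among the fixed ones.

\emph{Step 2: two modifications.} For $i=1,2$, let $\omega_i$ be any configuration obtained from $\omega$ by giving all $2d$ edges at $x$ lengths in $A_i$. We claim that $\omega_1$ and $\omega_2$ cannot both stall at $r$. Suppose that they do. Let $M_i$ be their matrices, and let $\psi_i$ be the vectors constructed for them as in \eqref{dist}, with the same $\Pi$ and $u_0$.

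If $\sigma_k$ takes different values on $A_1$ and $A_2$, we conjugate $M_2$ by the change of sign at the single vertex $x$, and we change the sign of $\psi_2(x)$. This preserves \eqref{dist} and \eqref{gap}. After it, $M_1$ and $M_2$ have the same signs on all edges. The matrices $\Delta_i=M_i-M$ are supported on $S\times S$, and \eqref{q} and (F3) give
\begin{equation}\label{order}
\Delta_1-\Delta_2\ge\tfrac12\kappa t^2\ge t^3\qquad\text{on }\RR^S .
\end{equation}
Let $g$ and $g_i$ be the restrictions to $S\times S$ of the inverses of $M_{Q_0}$ and $(M_i)_{Q_0}$. By Theorem~\ref{thI} and the Schur complement formula,
\begin{equation}\label{schur}
g_i^{-1}=g^{-1}+\Delta_i,\qquad t^2\le g^{-1}\le t^{-1},\qquad t^2\le g_i^{-1}\le t^{-1}.
\end{equation}
In particular $\|\Delta_i\|\le t^{-1}$.

\emph{Step 3: Green's identity.} Sum $\psi\,M_i\psi_i-\psi_i\,M\psi$ over $\Lambda\cap\{x_1<r'+s\}$. By \eqref{dist} the sum has modulus at most $2\varepsilon^2W^{-1/2}$. It equals $\langle\psi,\Delta_i\psi_i\rangle$ plus a boundary term involving the layers $r'+s-1$ and $r'+s$. On these layers $\psi$ and $\psi_i$ have norm at most $3K\varepsilon$, by \eqref{slab} on $\Lambda(r',r'+s)$. Therefore
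\begin{equation}\label{green}
|\langle\psi,\Delta_i\psi_i\rangle|\le\varepsilon .
\end{equation}

\emph{Step 4: the values of $\psi_i$ on $S$.} Let $\varphi=\psi_i-\psi$. Since $\Pi(\varphi|_{F_r})=0$, we have $\|\varphi\|_{F_r}^2\le c_{r+s}(\varphi)$. The rows of $M$ and $M_i$ with $x_1<r+s$ coincide, so \eqref{dist} gives
\[
\|\varphi\|_{F_r}\le\|\varphi\|_{F_{r+s}}+2\varepsilon .
\]
Also $\|M\varphi+\Delta_i\psi_i\|_X\le2\varepsilon$ and $\|\varphi\|_{F_{r'}}\le2\varepsilon$. Estimating $\|\varphi\|_{F_{r+s}}$ by \eqref{slab} on $X$, we find
\[
\|\varphi\|_{F_r}\le2K\|\Delta_i\psi_i\|+12K\varepsilon .
\]
Now apply \eqref{slab} to $\varphi+G_X\Delta_i\psi_i$, with the second term extended by zero outside $X$. Since $S$ is at distance at least $s$ from $F_r$, this gives
\[
\|\varphi+G_X\Delta_i\psi_i\|_S\le e^{-n}\|\psi_i\|_S+\varepsilon^{1/2}.
\]
By the choice of $x$, we can replace $G_X$ by $g$ and obtain
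\[
\|(1+g\Delta_i)\psi_i-\psi\|_S\le t^{20}\|\psi_i\|_S+\varepsilon^{1/2}.
\]
By \eqref{schur}, $(1+g\Delta_i)^{-1}=g_ig^{-1}$, and this matrix has norm at most $t^{-3}$. Put $\xi=g^{-1}(\psi|_S)$. Using $\|\psi\|_S\ge\varepsilon^{1/10}$, we conclude that
\begin{equation}\label{loc}
\|\psi_i-g_i\xi\|_S\le t^{13}\|\psi\|_S .
\end{equation}

\emph{Step 5: the contradiction.} By \eqref{schur},
\[
\langle\psi,\Delta_ig_i\xi\rangle=\langle\psi,\xi\rangle-\langle\xi,g_i\xi\rangle .
\]
By \eqref{green} and \eqref{loc}, the left side has modulus at most $2t^{12}\|\psi\|_S^2$ for $i=1,2$. Hence $\langle\xi,(g_2-g_1)\xi\rangle\le4t^{12}\|\psi\|_S^2$. On the other hand, \eqref{order} and \eqref{schur} give
\[
g_2-g_1\ge g_2-(g_2^{-1}+t^3)^{-1}\ge t^5/2,\qquad \|\xi\|\ge t^2\|\psi\|_S .
\]
Thus $\langle\xi,(g_2-g_1)\xi\rangle\ge\frac12t^9\|\psi\|_S^2$, a contradiction. This proves the claim of Step~2.

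\emph{Step 6: the probability.} The point $x$ depends on $\omega$ but not on $\omega_1,\omega_2$. So for one value of $i$, no admissible $\omega_i$ stalls. For $y\in Y$, let $B_y$ be the event that the conditional probability of no stall, given all edges not at $y$, is at least $\kappa^{2d}$. We have shown that a stall implies $\bigcup_{y\in Y}B_y$. By Markov's inequality,
\[
\PP\{\text{stall}\mid\cF_r\}\le|Y|\,\kappa^{-2d}\,\PP\{\text{no stall}\mid\cF_r\}.
\]
Since $1+|Y|\kappa^{-2d}\le1+(9s)^d\kappa^{-2d}\le n^{2d+1}$, the lemma follows.
\end{proof}

\paragraph{End of the proof.}
Put $D=n^{3d+4}T$. For $1\le r\le L-D-s$, let $E_r$ be the event that $\Lambda(r,r+D+s)$ is clean, $\nu(r)\le n^{d+2}$ and $\nu(r+D)\ge1$. On $E_r$, by \eqref{mono2}, there is a stall at all but at most $n^{d+2}$ of the $n^{3d+4}$ positions $r+jT<r+D$. By Lemma~\ref{switch}, the number of positions without a stall stochastically dominates a binomial variable with mean $n^{d+3}$. Hence $\PP(E_r)\le e^{-n}$. The same bound holds for the mirror images of these events under $x_1\mapsto L+1-x_1$.

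It remains to show that one of these at most $2L$ events occurs if $\Lambda$ is tame and sparse and $\|G_\Lambda\|>e^{\sqrt L}$. In that case there is a unit vector $\psi$ with $\|M\psi\|\le W^{-2}$. Choose $x^*$ with $|\psi(x^*)|\ge L^{-d/2}$. By symmetry we may assume $x_1^*\le(L+1)/2$. By \eqref{cone}, there is an advancing path of $\lceil L^{1/3}\rceil$ steps from $x^*$ along which $|\psi|\ge W^{-1/4}$. It meets one of any two consecutive layers in the range $[x_1^*,x_1^*+L^{1/3}]$.

Since $\Lambda$ is sparse and $n^{3d+9}\le L^{1/3}$, this range contains a clean slab of width $2D+2s+2$. So there is $\rho$ such that $\Lambda(\rho-s-D,\rho+s+D)$ is clean and
\[
w:=\max\big\{\|\psi\|_{F_{\rho-s}},\ \|\psi\|_{F_{\rho+s}}\big\}\ge W^{-1/4}.
\]
By \eqref{slab}, $\|\psi\|_{F_\rho}\le w/2$. Hence $c_\rho(\psi)\le w^2/4+2W^{-1}<w^2$. If the maximum is attained at $\rho-s$, then $\nu(\rho-s)\ge1$, and by \eqref{count} the event $E_{\rho-s-D}$ occurs. Otherwise the same reasoning applies after reflection. \qed

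\section{Proof of theorem \ref{thI} (initial scale estimate)}\label{sec5}

By (F2), a plaquette is frustrated with probability $\frac12\big(1-(\EE\sigma_e)^4\big)\ge\kappa$. The standard plaquettes of a $b$-cube are independent. So (F1) with $\delta=1$ and Chernoff's bound give
\[
\PP\{\Lambda\text{ is bad}\}\le2dL^de^{-1/t}+L^d\exp(-\kappa b^d/32).
\]
This is at most $\exp(-L^\zeta)$, because $b^d\ge1/(4t)$ and $L^\zeta\le t^{-1/2}$.

Let $\Lambda$ be good, and allow the lengths at one vertex to be changed within $R$. The change affects at most one standard plaquette of each $b$-cube. Since $|\sin kl|\ge\kappa t/2$ on $R$, the cube is tame. By \eqref{row}, the absolute row sums of $M_\Lambda$ are at most $8d/\kappa\le t^{-1}$, which is the upper bound in \eqref{gap}.

For the lower bound, let $B\subset\Lambda$ be a $b$-cube and put
\[
\mathcal D_B=\sum_{e=(x,y)\subset B}\big(\psi(x)-\sigma_e\psi(y)\big)^2 .
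\]
Let $u=|\psi|$, and let $\bar u$ be its mean over $B$. Since $|\psi(x)-\sigma_e\psi(y)|\ge|u(x)-u(y)|$, the Poincar\'e inequality on $B$ gives $\|u-\bar u\|_B^2\le b^2\mathcal D_B/4$.

On a frustrated plaquette, the form given by the four edges has lowest eigenvalue $2-\sqrt2>1/2$. Let $Z$ be the set of vertices of the frustrated standard plaquettes of $B$. Then $\|u\|_Z^2\le2\mathcal D_B$ and $|Z|\ge\kappa b^d/4$. Consequently
\[
|Z|\,\bar u^2\le2\|u\|_Z^2+2\|u-\bar u\|_B^2\le b^2\mathcal D_B,\qquad
\|\psi\|_B^2=b^d\bar u^2+\|u-\bar u\|_B^2\le\frac{5b^2}\kappa\,\mathcal D_B .
\]

For $0<\theta\le t$ one has
\[
t\,q_\theta(v,\sigma v')\ge\tfrac12(v-\sigma v')^2-t^2(v^2+v'^2).
\]
Cover $\Lambda$ by $b$-cubes contained in it, with overlap at most $2^d$. Since $b^2\le1/t$, we obtain
\[
M_\Lambda\ge\frac{\kappa t}{10\cdot2^d}-2dt^2\ge t^2 .
\]

Finally we use the Combes--Thomas argument. Conjugation by $e^{3m|\cdot-y|}$ changes $M_\Lambda$ by at most $(8d/\kappa)(e^{3m}-1)\le t^2/2$ in norm. Thus $|G_\Lambda(x,y)|\le2t^{-2}e^{-3m|x-y|}$, which is at most $e^{-2m|x-y|}$ for $|x-y|\ge L/10$. \qed

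\section{Proof of theorems \ref{th1}, \ref{th2} and \ref{th3}}

We now let $k$ vary in $I$. Constants, and the meaning of ``large'', may depend on $I$, $\mu$ and $t$. The sign convention for $M$ plays no role in bounds on $|G|$, and we drop it. Say that an $L$-cube $\Lambda$ is \emph{insulating at $k$} if it is tame, $M_\Lambda(k)$ is invertible, and $|G_\Lambda(x,y)|\le e^{-m|x-y|}$ for $|x-y|\ge L/10$.

\begin{lemma}\label{two}
Let $L$ be large, and let $\Lambda,\Lambda'$ be $L$-cubes at distance at least $2$. With probability at least $1-\exp(-L^{a\zeta/6})$, for every $k\in I$ at least one of them is insulating at $k$.
\end{lemma}

\begin{proof}
For large $p$, a $p$-cube that is good at $k'$ is regular at every $k$ with $|k-k'|\le e^{-p}$. Indeed, tameness gives $\|M(k)-M(k')\|\le C\exp(2p^{a/4}-p)$ on the cube, so its Green function changes by at most $e^{-p/2}$ in norm.

Apply \eqref{sparse} at the points of an $e^{-n}$-net of $I$. Outside an event of probability $Ce^{-2n}$, there is no $k\in I$ at which $\Lambda$ contains $n$ irregular $n$-cubes at mutual distances at least $2$.

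Let $\cT\subset I$ consist of the endpoints of $I$, the zeros of $\sin kl_e$ for the edges touching $\Lambda$, and the zeros of $\det M_\Lambda(k)$. By \eqref{q}, between its poles the matrix satisfies $\partial_kM_\Lambda\le-t\,d\,l_{\min}$. Hence $|\cT|\le CL^{2d}$, and
\[
\|G_\Lambda(k)\|+\max_e|\sin kl_e|^{-1}\le C/\dist(k,\cT),
\]
where the maximum is over the edges touching $\Lambda$. Put $p=\lfloor L^{a/5}\rfloor$. If $\dist(k,\cT)>e^{-p}$, then $\Lambda$ is tame at $k$, and it is insulating by Lemma~\ref{decay}.

The set $\cT$ is independent of the edges touching $\Lambda'$. By \eqref{bad}, outside an event of probability $CL^{3d}\exp(-p^\zeta)$, all $p$-cubes in $\Lambda'$ are good at all points of $\cT$. They are then regular whenever $\dist(k,\cT)\le e^{-p}$. At such $k$ the cube $\Lambda'$ is insulating by Lemma~\ref{box}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th1}]
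The passage from Lemma~\ref{two} to localization follows \cite{vDK,GK}. Let $J=\{k^2:k\in I\}$, and let $\Lambda_r(x)$ be the cube of side $2r+1$ centered at $x$. Let $f$ solve $-f''=k^2f$ with the vertex conditions, where $k\in I$. Suppose that $r$ is large and $\Lambda_r(x)$ is insulating at $k$. The vertex values of $f$ satisfy $Mf=0$ in this cube, and by tameness they control $f$ on its edges. Hence, for all edges $e$ within distance $r/4$ of $x$,
\begin{equation}\label{edi}
\|f\|_{L^2(e)}\le e^{-mr/3}\max_{|z-x|=r+1}|f(z)| .
\end{equation}
Conversely, $|f(z)|\le C\|f\|_{L^2(e)}$ for any edge $e$ at $z$.

By the Borel--Cantelli lemma, almost surely the conclusion of Lemma~\ref{two} holds for the pair $\Lambda_r(0),\Lambda_r(x)$ with $r=\lfloor|x|/3\rfloor$, for all large $|x|$. Let $f\ne0$ be a polynomially bounded solution with $k\in I$. By \eqref{edi}, the cube $\Lambda_r(0)$ is not insulating at $k$ when $r$ is large. So $\Lambda_r(x)$ is insulating, and \eqref{edi} shows that $f$ decays exponentially.

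We now use the eigenfunction expansion of \cite{LSS}. For our graphs it states that the spectral measure is carried by the energies that admit a nonzero solution with polynomially bounded $L^2$ norms on the edges. In $J$ all these energies are eigenvalues, and there are only countably many of them. So the spectrum in $J$ is pure point, with exponentially decaying eigenfunctions.

Let $(f_j)$ be an orthonormal basis of eigenfunctions for the spectral subspace of $J$. On this subspace $\|f\|_\infty^2\le C(\|f\|^2+\|f'\|^2)\le C'\|f\|^2$. Hence $\sum_j|f_j(z)|^2\le C'$ at every point $z$ of the graph, and
\[
Q_J(e,e')\le\sum_j\|f_j\|_{L^2(e)}\|f_j\|_{L^2(e')}\le C .
\]
Let $x\in e$ and $y\in e'$ be vertices, and let $r=\lfloor|x-y|/3\rfloor$ be large. On the event of Lemma~\ref{two} for $\Lambda_r(x)$ and $\Lambda_r(y)$, the bound \eqref{edi} applies to one factor in each term of the sum. The Cauchy--Schwarz inequality then gives $Q_J(e,e')\le Cr^de^{-mr/3}$. Taking the expectation proves the required bound, with any $\beta<a\zeta/6$.
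\end{proof}

\begin{proof}[Proof of Theorem~\ref{th2}]
Let $\lambda_1<\dots<\lambda_N$ be the lengths, so $N\ge2$. Choose a basis $b_1,\dots,b_p$ of the additive group they generate, and write $\lambda_j=\sum_iv_{ji}b_i$. The vectors $v_j\in\ZZ^p$ generate $\ZZ^p$. If they were all congruent modulo $2$, then $p=1$ and all $v_j$ would be odd, which is excluded. So there is $\epsilon\in\{0,1\}^p$ such that the integers $\langle v_j,\epsilon\rangle$ do not all have the same parity. Put
\[
\gamma=\tfrac18\min\{\lambda_1,\lambda_N-\lambda_1\},\qquad
\kappa=\min\Big\{\frac\gamma{\lambda_N},\ \frac12\min_j\mu\{\lambda_j\}\Big\},\qquad t=2u\lambda_N,
\]
where $u>0$ is so small that $t\le t_0(d,\kappa)$. Let
\[
\cK=\big\{k>0:\ \dist\big(k\lambda_j-\pi\langle v_j,\epsilon\rangle-u\lambda_j,\ 2\pi\ZZ\big)<u\gamma\ \text{ for all }j\big\}.
\]
This is the preimage, under $k\mapsto(kb_1,\dots,kb_p)$, of an open subset of $(\RR/2\pi\ZZ)^p$ that contains the point $(\pi\epsilon_i+ub_i)_i$. The $b_i$ are rationally independent, so $\cK$ has positive lower density by Weyl's equidistribution theorem.

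For $k\in\cK$, both values of $\sigma_k$ occur among the lengths. Moreover,
\[
7u\gamma\le\theta_k(\lambda_j)\le\tfrac98u\lambda_N,\qquad \theta_k(\lambda_N)-\theta_k(\lambda_1)\ge6u\gamma,
\]
while $\kappa t\le2u\gamma$. Thus (F1)--(F3) hold with $A_1=\{\lambda_1\}$ and $A_2=\{\lambda_N\}$, and Theorem~\ref{th1} gives (a).

These inequalities leave room. For $k\in I$ and small $\eta_0$, the law $\mu'$ is therefore carried by $R$, and (F2), (F3) hold with the $\eta_0$-neighborhoods of $\lambda_1$ and $\lambda_N$ as $A_1,A_2$. Also $\mu''\{|\sin kl|\le\delta\}\le C'\delta$, with $C'$ depending only on $C$ and $I$. So (F1) holds once $\eta_0C'\le e^{-1/t}$. This proves (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th3}]
Let $k=2\pi p/(l'-l)$. Then $e^{ikl_e}=e^{ikl}$ for every edge. So the plane wave $f$ in \eqref{plane} is a solution of modulus one in every configuration. Since $l'/l$ is irrational, $\sin kl\ne0$. The matrix $M(k)$ is then a nonconstant affine function of the lattice Laplacian and has no kernel in $\ell^2(\ZZ^d)$. Hence $k^2$ is not an eigenvalue of $H$.

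Let $g\in C_c^\infty(0,\infty)$ with $g(k^2)=1$. Write $g(H)=\int\phi(\tau)\cos(\tau\sqrt H)\,d\tau$ with a Schwartz function $\phi$. Waves on the graph travel with speed one, by the usual energy estimate. So the sum $\sum_{e'}1_e\cos(\tau\sqrt H)1_{e'}f$ has $O(1+|\tau|^d)$ nonzero terms and equals $\cos(\tau k)\,1_ef$. Integrating in $\tau$ gives
\[
1_ef=\sum_{e'}1_e\,g(H)\,1_{e'}f .
\]
Take such functions $g$ with $|g|\le1$ and with supports shrinking to $k^2$. Each term on the right tends to zero, because $k^2$ is not an eigenvalue. If $\sum_{e'}Q_J(e,e')$ were finite, dominated convergence would give $1_ef=0$, which is false.
\end{proof}

\end{document}
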